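# The Complexity of Reasoning with Pretransitive Roles

Claude

*Autonomous unpublished manuscript*

## 1 Introduction

Declaring a role transitive, $R\circ R\sqsubseteq R$, costs little in a Description Logic (DL). Concept satisfiability for $\mathcal{ALC}$ stays in PSpace, even with inverse roles (Tobies, 2001, Chapter 6). This paper determines what happens when one factor is added on each side:
$$R\circ R\circ R\sqsubseteq R\circ R .$$
We show that satisfiability is then complete for the fast-growing complexity class at the Veblen ordinal $\varphi_\omega(0)$, far above $\varepsilon_0$. Consequently, the finite model property of this logic is a true statement that Peano Arithmetic (PA) cannot prove. The same holds for every inclusion $R^n\sqsubseteq R^m$ with $2\le m<n$.

### 1.1 Pretransitive Roles

By the correspondence between DLs and modal logics (Schild, 1991), $\mathcal{ALC}$ with one role satisfying $R^n\sqsubseteq R^m$ is the modal logic
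$$\mathsf K_{n,m}=\mathsf K\oplus(\Diamond^np\to\Diamond^mp).$$
Its finite model property is the subject of Problem 11.2 of Chagrov and Zakharyaschev (1997) and Problem 6 of Wolter and Zakharyaschev (2007).

Gabbay (1972) settled the cases in which one exponent is 1. For $n<m$, Ostropolski-Nalewaja and Lyon (2024) address decidability, and Knudstorp (2025) proves the finite model property. In the remaining *pretransitive* case $2\le m<n$, the finite model property is known for extensions of bounded height (Kudinov & Shapirovsky, 2015) and for certain pretransitive analogues of $\mathsf{K4}$ (Dvorkin, 2024). A preprint of Lin and Ma (2018) announces it for $\mathsf K_{3,2}$. The later papers of Dvorkin and Knudstorp list that case as open, and we do not use the preprint.

Our subject is the complexity of the pretransitive case. PSpace-hardness follows from Ladner (1977). To the best of our knowledge, neither an upper complexity bound nor a non-elementary lower bound has been published.

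### 1.2 Blocking and Counting

The labels in our upper bound resemble those in the *refined blocking* of Tobies (2001). There, the information needed to close a cycle is kept in a separate label, which changes monotonically along a transitive role and is compared by inclusion. Our blocking labels are also monotone and compared by inclusion, but they contain trees, and the relevant trees are discovered during the run. The discovery process is a backward saturation as in well-structured systems (Abdulla et al., 1996). The choice of maximal labels follows the maximal-point method of Fine (1985).

The lower bound shows that the cost of these trees is inherent. It builds on the *budget* technique of Urquhart (1999) and Schnoebelen (2010): a computation that may lose counter units is reliable if one can verify afterwards that all units are still present. With ordinals stored in words, this technique reaches level $\omega^\omega$ (Chambart & Schnoebelen, 2008) and, with priorities, level $\varepsilon_0$ (Haase et al., 2014). The new ingredient here is a recursion in which a tree on one side of a computation certifies the budget used to grow the next tree on the other side.

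### 1.3 Outline and Structure

- Section 2 defines the logics and the complexity class.
- Section 3 relates bad sequences of trees to ordinals below $\varphi_\omega(0)$.
- Section 4 proves the upper bound (Theorem 4.5).
- Sections 5 and 6 introduce two intermediate formalisms, gap systems and interval programs.
- Section 7 proves the matching lower bound (Theorem 7.5) and the independence result (Corollary 7.7).
- Section 8 summarizes.

## 2 Preliminaries

### 2.1 Syntax and Semantics

Throughout, $2\le m<n$ are fixed and $d=n-m$.

**Definition 2.1.** Concepts are built from concept names with $\neg,\sqcap,\sqcup,\exists R$ and $\forall R$, for a single role $R$, and have the usual semantics. We write $\exists R^i$ and $\forall R^i$ for $i$ nested restrictions. A *TBox* is a finite set of inclusions $C\sqsubseteq D$. An interpretation is

- *pretransitive* if $R^n\subseteq R^m$, and
- *weakly pretransitive* if $R^{m+jd}\subseteq R^0\cup\dots\cup R^m$ for all $j\ge0$.

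A concept is *satisfiable* w.r.t. a TBox if it has an instance in a pretransitive model of the TBox. ⋄

Pretransitive interpretations are weakly pretransitive. For $n=m+1$, the weak notion is *$m$-transitivity*, $R^{m+1}\subseteq R^0\cup\dots\cup R^m$. By Sahlqvist's theorem, $\mathsf K_{n,m}$ and the least $m$-transitive logic are complete for the respective frames.

In a weakly pretransitive interpretation, $R^*=\bigcup_{i<n}R^i$. Hence a TBox $\mathcal T$ can be internalized: if $C_{\mathcal T}$ is the conjunction of its axioms, read as implications, then $C$ and $\mathcal T$ may be replaced by $C\sqcap\bigsqcap_{i<n}\forall R^i.C_{\mathcal T}$.

### 2.2 A Fast-Growing Complexity Class

Let $\varphi_0(\alpha)=\omega^\alpha$, let $\varphi_{k+1}$ enumerate the fixed points of $\varphi_k$, and let $\varphi_\omega(0)=\sup_k\varphi_k(0)$. Thus $\varphi_1(0)=\varepsilon_0$. We use the following standard properties (Schütte, 1977).

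- Each $\varphi_k$ is strictly increasing and continuous.
- The ordinals below a value of $\varphi_k$ are closed under natural sum $\oplus$ and under $\varphi_j$ for $j<k$.
- Each $\alpha<\varphi_k(0)$ is uniquely a non-increasing sum of terms $\varphi_j(\beta)$ with $j<k$ and $\beta<\varphi_j(\beta)$.

The *norm* $|\alpha|$ counts the symbols $\varphi$ in the hereditary normal form of $\alpha$. Normal forms can be compared in elementary time. Put $\mathrm{tow}(0)=1$ and $\mathrm{tow}(i+1)=2^{\mathrm{tow}(i)}$.

**Definition 2.2.** Let $\ell(k)$ be the greatest length of a sequence
$$\varphi_k(0)>\alpha_1>\dots>\alpha_\ell\qquad\text{with }|\alpha_i|\le\mathrm{tow}(k+i).$$
Put $H(k)=\mathrm{tow}(k+\ell(k))$. The class $\mathbf F_{\varphi_\omega(0)}$ consists of the languages decidable in time $H(p(|x|))$ for some elementary $p$. Hardness refers to elementary many-one reductions. ⋄

This is a norm-based Hardy function in the manner of Buchholz et al. (1994), and the class is patterned on those of Schmitz (2016).

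The *greedy* sequence, which always takes the largest permitted ordinal, dominates every other sequence pointwise. It therefore has length $\ell(k)$, and $H(k)$ is computable in time elementary in $H(k)$. Since $H(k+1)\ge2^{H(k)}$, any elementary overhead is absorbed by adding a constant to $k$.

## 3 Trees and Ordinals

Trees are finite, unordered and labelled, and are written $a(t_1,\dots,t_r)$. The number of nodes of $t$ is $|t|$.

**Definition 3.1.** An *embedding* of $s$ into $t$ is a label-preserving map that sends proper descendants to proper descendants. It need not be injective or preserve the root. We write $s\preceq t$ if there is one, and say that $t$ *avoids* $s$ otherwise. A sequence of trees is *bad* if each member avoids all earlier ones. ⋄

### 3.1 From Bad Sequences to Ordinals

We use the method of residuals, which goes back to de Jongh and Parikh (1977).

**Lemma 3.2.** *Let $k\ge6$. A bad sequence $t_1,t_2,\dots$ over fewer than $k$ letters with $|t_i|\le k^i$ has length at most $\ell(k)$.*

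**Proof.** We describe sets of trees by expressions $\emptyset$, $E\cup E'$, $a(E)$ and $\Gamma[E]$. Here $a(E)$ denotes $E$ together with all $a(s_1,\dots,s_r)$ with $s_i\in E$. The expression $\Gamma[E]$ denotes the closure of $E$ under these operations for all letters $a\in\Gamma$. We identify $\emptyset[E]$ with $E$. Define
$$o(\emptyset)=0,\qquad o(E\cup E')=o(E)\oplus o(E'),$$
$$o(a(E))=\varphi_0(o(E)+1),\qquad o(\Gamma[E])=\varphi_{|\Gamma|}(o(E)+1).$$
If $\|E\|$ counts the constructors $a(\cdot)$ and $\Gamma[\cdot]$ in $E$, then $|o(E)|=2\|E\|$.

For $t\in F$ we define an expression $F/t$ by recursion on $F$ and then on $t$. If $F$ is $E\cup E'$, $E'\cup E$, $a(E)$ or $\Gamma[E]$ with $t\in E$, replace $E$ by $E/t$. Otherwise $t=a(t_1,\dots,t_r)$, and we set
$$a(E)/t=E\cup\bigcup_i a(E/t_i),\qquad \Gamma[E]/t=(\Gamma\setminus\{a\})\Bigl[E\cup\bigcup_i a(\Gamma[E]/t_i)\Bigr].$$
The same recursion proves three properties.

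1. $F/t$ contains every member of $F$ that avoids $t$. Indeed, if a tree avoids $a(t_1,\dots,t_r)$, then for each of its $a$-nodes some $t_i$ is avoided by all subtrees below that node.
2. $o(F/t)<o(F)$. This follows from the monotonicity and closure properties of the $\varphi_j$.
3. $\|F/t\|<2|t|\,\|F\|$. In the last case, for instance, the left side is at most $\|F\|+\sum_i2|t_i|\,\|F\|$.

Let $E_0=\Sigma[\emptyset]$, where $\Sigma$ is the alphabet, and let $E_i=E_{i-1}/t_i$. This is defined by (1) and badness. The ordinals $o(E_i)$ descend below $\varphi_k(0)$, and $|o(E_i)|\le2(2k^i)^i\le\mathrm{tow}(k+i)$. ∎

### 3.2 From Ordinals to Bad Sequences

**Lemma 3.3.** *From $k$ and $\gamma<\varphi_k(0)$ one can compute, in elementary time, a tree $\mathrm{code}_k(\gamma)$ over $2k+1$ letters such that $\mathrm{code}_k(\gamma)\preceq\mathrm{code}_k(\gamma')$ implies $\gamma\le\gamma'$.*

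**Proof.** For the induction we admit all $\gamma<\varphi_\omega(0)$ and allow leaves labelled by ordinals. An embedding must send such a leaf to an ordinal leaf with at least the same value. Besides the stated implication, we maintain two properties:

- $\mathrm{code}_k(\gamma)$ contains a fixed letter $\mathsf a$;
- each of its ordinal leaves $\delta$ satisfies $\varphi_k(\delta)\le\gamma$.

In particular, there are no ordinal leaves when $\gamma<\varphi_k(0)$.

For $\gamma=\omega^{\delta_1}+\dots+\omega^{\delta_r}$ in Cantor normal form, $\mathrm{code}_0(\gamma)$ is a path of $r+1$ nodes $\mathsf a$, with a leaf $\delta_i$ attached to the $i$-th node. An embedding into $\mathrm{code}_0(\gamma')$ sends $\delta_i$ to some $\delta'_j$ with $j\ge i$. Hence $\delta_i\le\delta'_i$ for all $i\le r$, and $\gamma\le\gamma'$.

For $\mathrm{code}_{k+1}$ we use two new letters $\#$ and $\flat$, and recursion on $\gamma$.

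- If $\gamma\ge\varphi_{k+1}(0)$, let $\xi$ be maximal with $\beta:=\varphi_{k+1}(\xi)\le\gamma$. Put $\theta_0=\beta+1$, and call a leaf $\xi$ a *tip*.
- Otherwise put $\theta_0=0$, and call a leaf $\flat$ a tip.

Let $\theta_{e+1}=\varphi_k(\theta_e)$. These ordinals converge to the least value of $\varphi_{k+1}$ above $\gamma$. For $\delta<\theta_e$ define a tree $S_e(\delta)$ as follows.

- $S_0(\beta)=\#(\mathsf a(\text{tip}))$, and $S_0(\delta)=\#(\text{tip},\mathrm{code}_{k+1}(\delta))$ for $\delta<\beta$.
- For $e>0$, take $\mathrm{code}_k(\delta)$. Replace each ordinal leaf $\eta$, which is below $\theta_{e-1}$, by $S_{e-1}(\eta)$. To each remaining node of $\mathrm{code}_k(\delta)$, called a *skeleton node*, attach a path of $e$ nodes $\#$ followed by a tip. Finally, add a root $\#$.

Set $\mathrm{code}_{k+1}(\gamma)=S_e(\gamma)$ for the least $e$ with $\gamma<\theta_e$. The nested codes of ordinals below $\beta$ have only ordinal leaves below $\xi$. So they contain no tips, and the two auxiliary properties hold.

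The *weight* of a node is the largest number of letters $\#$ on a path from it to a tip, or $-\infty$ if there is no such path. An embedding between trees with the same kind of tip cannot decrease weights. The root of $S_e(\delta)$ is its only node of weight $e+1$.

**Claim.** *For fixed $\theta_0$, $S_e(\delta)\preceq S_e(\delta')$ implies $\delta\le\delta'$.*

The root is mapped to the root. Let $e=0$ and $\delta'<\beta$. Then $\mathsf a(\text{tip})$ has no image, so $\delta<\beta$. The nested code of $\delta$ embeds into that of $\delta'$, and induction on $\gamma$ applies.

Let $e>0$. The nodes of weight $e$ are the skeleton nodes, the roots of the inserted trees $S_{e-1}(\eta)$, and the first nodes of the attached paths. Skeleton nodes are the only ones among these not labelled $\#$, so they are mapped to skeleton nodes. Inserted trees contain $\mathsf a$, so their roots are mapped to roots of inserted trees. Induction on $e$ now gives $\mathrm{code}_k(\delta)\preceq\mathrm{code}_k(\delta')$, which proves the claim.

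Suppose that $\mathrm{code}_{k+1}(\gamma)=S_e(\gamma)$ embeds into $\mathrm{code}_{k+1}(\gamma')=S_{e'}(\gamma')$ although $\gamma>\gamma'$. Comparing the largest ordinal leaves shows that both codes use the same $\theta_0$. Minimality gives $e\ge e'$, and the weights give $e\le e'$. The claim yields a contradiction.

It remains to bound the computation. Every ordinal encoded during the recursion is a subterm of the normal form of $\gamma$. Moreover $\gamma<\theta_{|\gamma|+1}$, because subterms with head $\varphi_j$, $j>k$, are below $\theta_0$, and each other symbol raises the required index by at most one. Hence $\mathrm{code}_k(\gamma)$ has height $(|\gamma|+2)^{O(k+1)}$ and out-degree at most $k+2$. ∎

## 4 Reasoning with Tree Labels

Fix a concept $C$ and a TBox $\mathcal T$, with $C$ and $C_{\mathcal T}$ in negation normal form.

### 4.1 The Algorithm

A *type* is a clash-free set of subconcepts of $C$ and $C_{\mathcal T}$ that contains $C_{\mathcal T}$, both conjuncts of each of its conjunctions, and a disjunct of each of its disjunctions. A *colour* is a type together with a *phase* in $\mathbb Z_d$. We write $a\to b$ if the phase of $b$ is that of $a$ plus one, and $\forall R.D\in a$ implies $D\in b$. Let $\kappa\ge1$ bound the number of colours, and put $k=\kappa^m+n+3$.

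**Definition 4.1.** A *tableau* is a coloured directed graph with $R^n\subseteq R^m$ whose edges respect $\to$, and in which each node containing $\exists R.D$ has a successor containing $D$. A tree of colours *occurs* in a tableau if some colour-preserving map sends each of its edges to a non-empty path. ⋄

The concept $C$ is satisfiable w.r.t. $\mathcal T$ iff some tableau has a node containing $C$. A tableau is a model by induction on concepts. Conversely, the product of a model with the directed $d$-cycle gives a tableau, since $n\equiv m\pmod d$.

A tree of colours has two kinds of *demands*, each with a possibly empty set of *replies*.

- A node $\nu$ of colour $a$ with $\exists R.D\in a$ is a demand. A reply attaches to $\nu$ a leaf $b$ with $a\to b$ and $D\in b$.
- A node $\nu$ of colour $a$ and a node $\mu$ of colour $a'$ that lies $n$ levels below it form a demand if the phase of $a'$ is that of $a$ plus $m$. A reply picks $a\to b_1\to\dots\to b_{m-1}\to a'$ and attaches $b_1(\cdots b_{m-1}(s)\cdots)$ to $\nu$, where $s$ is a copy of the subtree at $\mu$.

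**Algorithm 4.2.** Maintain a list $\Phi$ of trees, initially empty. Call a tree *admissible* if it avoids all members of $\Phi$. While some admissible tree has a demand without an admissible reply, append a smallest such tree to $\Phi$. Then answer "satisfiable" iff some admissible one-node tree contains $C$. ⋄

### 4.2 Termination

**Lemma 4.3.** *The algorithm makes at most $\ell(k)$ iterations, and the $i$-th loop test takes time elementary in $k+i$.*

**Proof.** Let $t$ be admissible and have a demand without an admissible reply. For each of the at most $\kappa^{m-1}$ replies, fix an embedding of a member of $\Phi$. Keep the root of $t$, the nodes of the demand, the path between them, and every node that is hit by one of these embeddings, itself or through its copy. Delete all other nodes, passing their children to their parents.

The result embeds into $t$, so it is admissible. It still has a demand without an admissible reply. Its size is at most $n+2+\kappa^{m-1}\max_{s\in\Phi}|s|$.

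Thus the $i$-th tree has size at most $k^i$ and can be found by exhaustive search. The list $\Phi$ is bad, so Lemma 3.2 applies. ∎

### 4.3 Soundness and Completeness

**Lemma 4.4.** *If $C$ is satisfiable w.r.t. $\mathcal T$, the algorithm answers "satisfiable". If it gives this answer, there is a finite tableau containing $C$.*

**Proof.** If a tree occurs in a tableau, each of its demands has a reply that also occurs. For the second kind of demand, this is because a path of length at least $n$ and congruent to $m$ modulo $d$ can be replaced by one of length $m$. By induction, no member of $\Phi$ occurs in any tableau. This proves the first statement.

For the second, let $\Pi$ consist of all subtrees of members of the final list $\Phi$. For $t=a(t_1,\dots,t_r)$ put
$$\mathbf L(t)=\{s\in\Pi\mid s\preceq t\},\qquad \mathbf B(t)=\bigcup_i\mathbf L(t_i).$$
The *label* of $t$ is $(a,\mathbf B(t))$. It determines $\mathbf L(t)$, which consists of $\mathbf B(t)$ and those $a(s_1,\dots,s_j)\in\Pi$ with all $s_i\in\mathbf B(t)$. We therefore apply $\mathbf L$ and $\mathbf B$ to labels as well.

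Call the label of a tree *stable* if every demand in every tree with this label has a reply with the same label. Replies can only enlarge $\mathbf B$. Hence a label is stable if its $\mathbf B$ is maximal among the admissible trees of its root colour. In particular, some stable label has a colour containing $C$.

**Claim.** *If $x$ is stable and $\mathbf L(t)\subseteq\mathbf B(x)$, there is a stable $y$ with the root colour of $t$ such that $\mathbf B(t)\subseteq\mathbf B(y)$ and $\mathbf L(y)\subseteq\mathbf B(x)$.*

Choose a label $y$ with this colour and these inclusions such that $\mathbf B(y)$ is maximal. Consider a demand in a tree $s$ with label $y$. Attaching $s$ to the root of a tree with label $x$ leaves that label unchanged. Stability of $x$ gives a reply that turns $s$ into some $s'$ with $\mathbf L(s')\subseteq\mathbf B(x)$. By maximality, $s'$ has label $y$. This proves the claim.

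Take the stable labels as nodes. Draw an edge from $x$ to $y$ iff their colours satisfy $\to$ and $\mathbf L(y)\subseteq\mathbf B(x)$. Existential restrictions have witnesses by stability and the claim.

Let $x_0,\dots,x_n$ be a path. Choose trees $s_i$ with labels $x_i$. For $i=n-1,\dots,0$, attach the tree grown from $s_{i+1}$ to the root of $s_i$. No label changes, and the roots of $s_0$ and $s_n$ form a demand. Stability of $x_0$ supplies a branch $b_1(\cdots b_{m-1}(s_n)\cdots)$ whose $\mathbf L$ is contained in $\mathbf B(x_0)$. Applying the claim $m-1$ times along this branch gives a path $x_0,y_1,\dots,y_{m-1},x_n$. ∎

### 4.4 Complexity

Since $k$ is exponential in the size of the input, Lemmas 4.3 and 4.4 yield:

**Theorem 4.5.** *Satisfiability of $C$ w.r.t. $\mathcal T$ is decidable in time $H(2^{O(|C|+|\mathcal T|)})$, and satisfiable inputs have finite pretransitive models.*

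## 5 Gap Systems

For the lower bound we first isolate a combinatorial problem, which takes the place that domino problems have at lower complexity levels.

**Definition 5.1.** A *gap system* consists of a finite set of colours, two of which are $e^-$ and $e^+$, and finitely many rules $(A,B)\Rightarrow\Gamma$. Here $A,B$ are colours and $\Gamma$ is a possibly empty set of colours. A *model* is a coloured set with a transitive relation $<$ such that:

- some element of colour $e^-$ is below some element of colour $e^+$;
- for every rule $(A,B)\Rightarrow\Gamma$ and all $x<w$ of colours $A,B$, there is a $y$ with $x<y<w$ and colour in $\Gamma$. ⋄

A gap rule lengthens a chain, whereas $R^n\sqsubseteq R^m$ shortens a path. We reconcile the two by representing $x<w$ through arbitrarily long paths.

**Lemma 5.2.** *From a gap system one can compute, in polynomial time, a concept $C$ and a TBox $\mathcal T$ such that:*

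1. *if the system has a model, then $C$ is satisfiable w.r.t. $\mathcal T$;*
2. *if $C$ has an instance in a weakly pretransitive model of $\mathcal T$, then the system has a model.*

**Proof.** Number the rules $(A_j,B_j)\Rightarrow\Gamma_j$ by $j=2,\dots,r+1$. Choose the least $J\ge r+m+3$ coprime to $d$. We use concept names $M_A,P_A^i,Q_A^i,S_i$ for colours $A$ and $i\in\mathbb Z_J$. For every instance of a row in the table, $\mathcal T$ contains
$$X\sqsubseteq\forall R^o.(\exists R^{m-o}.Y\to Z)\qquad\text{and}\qquad X\sqsubseteq\forall R^l.\neg Y\quad(0\le l<m).$$

| $X$ | $Y$ | $Z$ | $o$ |
|---|---|---|---|
| $M_A$ | $Q_B^0$ | $P_A^0$ | $1$ |
| $P_A^i$ | $Q_B^{i+1}$ | $P_A^{i+1}$ | $1$ |
| $P_A^1$ | $M_B$ | $Q_B^1$ | $m-1$ |
| $P_A^{i+1}$ | $Q_B^i$ | $Q_B^{i+1}$ | $m-1$ |
| $P_{A_j}^0$ | $Q_{B_j}^j$ | $\bigsqcup_{D\in\Gamma_j}M_D$ | $1$ |

We add $S_i\sqsubseteq P^i_{e^-}\sqcap\exists R.S_{i+1}$ and $S_1\sqsubseteq\exists R^m.M_{e^+}$, and put $C=M_{e^-}\sqcap\exists R.S_0$. A pair of points in $X$ and $Y$, for some row, is called *active*.

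*(1)* Take a model of the system, with $x_0<w_0$ of colours $e^-,e^+$. We create the following points.

- For each element $x$ of colour $A$, there are points $p_x^i\in P_A^i$ and $q_x^i\in Q_A^i$, *located at* $x$.
- For each $x<w$ to which rule $j$ applies, choose a witness $y$ and create a *main point* $g_{x,w,j}$ located at $y$.
- There are two further main points, located at $x_0$ and $w_0$.

A main point located at an element of colour $A$ belongs to $M_A$. Let $S_i=\{p^i_{x_0}\}$. The *short edges* are
$$p_x^i\to p_x^{i+1},\qquad q_x^{i+1}\to q_x^i,\qquad p_x^0\to g_{x,w,j},$$
and $q_y^1\to g\to p_y^0$ for each main point $g$ located at $y$. A *long edge* is a path of length $m-1$ with fresh unlabelled inner points. Long edges lead from $p_x^i$ to $q_w^i$ whenever $x<w$, and from $g_{x,w,j}$ to $q_w^j$.

Consider a path of length at most $m$ joining an active pair. It uses a long edge: $q$-points are entered from other points only in this way, and $p^0$ is more than $m$ short edges away from $p^1$. So it consists of at most two edges. The relevant possibilities are these.

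- From $p^i$, one edge leads to a point $q^i$. Two edges lead to $q^{i+1}$ via $p^{i+1}$, to $q^{i-1}$ via $q^i$, or, if $i=0$, to $q^j$ via $g_{x,w,j}$.
- From a main point, a point $q^0$ is reached only via $p^0$.
- From $p^1$, a main point is reached only via $q^1$.

The index differences $0,1,-1,j$ are distinct modulo $J$. Hence all axioms hold. Moreover, if an active pair is joined by any path, its locations satisfy $x<w$, so it is joined by a path of length $m$.

In $\omega$ rounds, add a path of length $m$ with fresh unlabelled inner points for each pair in $R^n\setminus R^m$. Reachability among old points is unchanged, so such a pair is never active. A path between old points that uses a new path is either that path or longer than $m$. Thus the axioms are preserved, and the limit is pretransitive.

*(2)* Pass to an $\omega$-saturated elementary extension of the given model. It is still weakly pretransitive.

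A *$P_A$-chain* is a path whose points lie in $P_A^i,P_A^{i+1},\dots$ in turn. A *$Q_B$-chain* is defined likewise, with decreasing indices. Write $x\leadsto_l w$ if some path from $x$ to $w$ contains a chain of either kind with $l$ points. This is first-order definable because $R^*$ is.

Suppose $x\in M_A$, and a path from $x$ to $w$ contains a long $Q$-chain. Given a path from some point into this chain, we can extend it by at most $m+Jd$ steps so that it ends at a prescribed index and has length in $m+d\mathbb N$. This uses the Chinese remainder theorem. If the ends of the extended path are active, weak pretransitivity and the second axiom join them by a path of length exactly $m$. The first axiom then labels its second point.

Applying this with the first row, and then repeatedly with the second, produces a $P_A$-chain between $x$ and $w$. Its length tends to infinity with that of the $Q$-chain. Symmetrically, if $w\in M_B$, the third and fourth rows turn a long $P$-chain into a long $Q_B$-chain lying between its first point and $w$.

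Now let $x\in M_{A_j}$ and $w\in M_{B_j}$, with $x\leadsto_l w$ for all $l$. By these conversions there are arbitrarily long $P_{A_j}$-chains between $x$ and $w$. Convert the second half of such a chain into a $Q_{B_j}$-chain. Apply the fifth row to a point near the end of the first half and a point near the beginning of the new chain. For every $l$, this gives a point $y$ in some $M_D$, $D\in\Gamma_j$, with $x\leadsto_l y\leadsto_l w$. By saturation, one $y$ works for all $l$.

Hence the pairs $(x,A)$ with $x\in M_A$, ordered by $\bigcap_l\leadsto_l$, satisfy all rules. The axioms for the $S_i$ and saturation supply the initial pair. ∎

## 6 Interval Programs

Gap systems are inconvenient to program directly. This section provides a language in which counters are stored between two elements of a coloured order, called *anchors*.

### 6.1 Syntax and Semantics

**Definition 6.1.** An *interval program* has counters $1,\dots,r$ and finite sets of states, anchor colours and instructions. The states include $q_0$ and $\mathsf{stop}$, and the colours include $e^-$ and $e^+$. Each instruction has a source state and target states, all distinct.

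Consider a set of coloured anchors with a transitive relation $<$. A *position* is a tuple $(q,x,v,w)$ with a state $q$, anchors $x<w$ and $v\in\mathbb N^r$. A set $\mathcal P$ of positions is an *invariant* if it contains some $(q_0,x,0,w)$ with colours $e^-,e^+$, and the following holds for each $(q,x,v,w)\in\mathcal P$ and each instruction with source $q$.

| Instruction | Targets | $\mathcal P$ contains |
|---|---|---|
| $\mathsf{inc}\,c$, $\mathsf{dec}\,c$, $\mathsf{reset}\,c$ | $q'$ | $(q',x,v',w)$ for the updated vector $v'$, provided $v'\ge0$ |
| $\mathsf{move}(-,a)$ | $q'$ | $(q',x',v,w)$ for all $x'\le x$ of colour $a$ |
| $\mathsf{move}(+,a)$ | $q'$ | $(q',x,v,w')$ for all $w'\ge w$ of colour $a$ |
| $\mathsf{choose}$ | a set $Q'$ | $(q',x,v,w)$ for some $q'\in Q'$ |
| $\mathsf{split}(a,s)$ | $q^-,q^+$ | $(q^-,x,v^{\le s},y)$ and $(q^+,y,v^{>s},w)$ for some $y$ of colour $a$ |

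The vectors $v^{\le s}$ and $v^{>s}$ keep the indicated counters and set the others to zero. The state $\mathsf{stop}$ is never a source. It is a target only as $q^-$ with $s=0$, or as $q^+$ with $s=r$.

Two positions are *in series* if the right anchor of one is $\le$ the left anchor of the other. An invariant is *separated* if this never happens for two of its positions whose states differ from $\mathsf{stop}$ and are either equal or the source and a target of one instruction. ⋄

It helps to read this as a game. *Builder* supplies the order, resolves $\mathsf{choose}$, and picks the anchor in a split. *Spoiler* makes all other choices. Builder loses only at a $\mathsf{choose}$ without targets, which we call $\mathsf{lose}$. The positions reachable under a strategy that avoids $\mathsf{lose}$ form an invariant.

### 6.2 Reduction to Gap Systems

Counters will be copied by sweeps that alternate in direction. Computing by sweeps of insertions is familiar from leftist grammars (Jurdziński, 2008).

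**Lemma 6.2.** *From an interval program one can compute, in polynomial time, a gap system such that:*

1. *if the system has a model, then the program has an invariant;*
2. *if the program has a separated invariant over an order with exactly one anchor of each colour $e^\pm$, then the system has a model.*

**Proof.** Represent $v$ by the word $u_v=(1\bar1)^{v_1}\cdots(r\bar r)^{v_r}\dashv$. Adjacent letters of this word differ. The *value* of an arbitrary word is the vector counting its letters $1,\dots,r$.

Each instruction receives a transducer with initial state 0. A transition reads at most one letter and writes at most one. The letter $\dashv$ is never read or written.

- For $\mathsf{move}$ and $\mathsf{choose}$, a single final state copies all letters.
- For $\mathsf{reset}\,c$, a single final state copies the letters other than $c,\bar c$.
- For $\mathsf{inc}\,c$, states 0 and 2 copy all letters, and 2 is final. Two transitions $0\to1\to2$ write $c,\bar c$ without reading.
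- For $\mathsf{dec}\,c$, these two transitions instead read $c,\bar c$ without writing.
- For $\mathsf{split}(a,s)$, state 0 copies the letters of counters $\le s$, and state 1 copies the others. A silent transition leads from 0 to 1. Both states are final.

In a split, state 0 *serves* $q^-$ and state 1 serves $q^+$. In the other transducers, every state serves all targets.

The colours of the system are the anchor colours, the *store colours* $[q,\xi]$ for states $q$ and letters $\xi$, and the *work colours*. A work colour records an instruction, a transducer state, the last letter read so far, and the output of the latest transition.

The rules are as follows. In (G1)–(G5), we fix an instruction with source $q$. Then $W$ ranges over its work colours, and $W_0$ is the initial one.

- **(G0)** $(e^-,e^+)\Rightarrow\{[q_0,\dashv]\}$.
- **(G1)** $(a,[q,\xi])\Rightarrow\{W_0\}$ for every anchor colour $a$. For $\mathsf{move}(-,a)$, only its own colour is used.
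- **(G2)** $(W,[q,\xi])\Rightarrow\{W'\}$ if a transition leads from $W$ to $W'$ and either reads nothing, or reads $\xi$ where $\xi$ differs from the last letter recorded in $W$.
- **(G3)** $(W,a)\Rightarrow\{[q',\dashv]\mid W\text{ serves }q'\}$ for final $W$ and every anchor colour $a$. For $\mathsf{move}(+,a)$, only its own colour is used.
- **(G4)** $(W,[q',\xi])\Rightarrow\{[q',\eta]\}$ if $W$ serves $q'$ and has just written $\eta\ne\xi$.
- **(G5)** $(W,[q^+,\xi])\Rightarrow\{a\}$ if $W$ is in state 0 of $\mathsf{split}(a,s)$.

*(1)* In a model, let $\mathcal P$ contain $(q,x,v,w)$ if some chain between the anchors $x$ and $w$ spells $u_v$ in the colours $[q,\cdot]$. Rule (G0) gives the initial position.

Given such a chain and an enabled instruction, apply (G1) and then (G2), always with the next cell to be read as partner, or with $\dashv$ at the end. For a reset, skip the letters of the affected counter. This gives a chain of work cells that writes the updated counters. Rule (G3) adds $\dashv$, and (G4) copies the output from right to left. For a move, use the new anchor in (G1) or (G3).

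For a split, first build the chain for $q^+$. Rule (G5) puts an anchor $y$ between the last work cell in state 0 and this chain. Then (G3), applied at $y$, and (G4) build the chain for $q^-$. Hence $\mathcal P$ is an invariant.

*(2)* Fix Builder's choice for each position of $\mathcal P$ and each instruction. We add two kinds of cells to the anchors. Each cell has a *left end* and a *right end*, which are anchors.

A *store* consists of a position $(q,x,v,w)\in\mathcal P$ and a word of value at most $v$ that ends with its only $\dashv$. It has one cell per letter, with the evident colour and ends $x,w$.

A *work cell* consists of a store, an instruction with source $q$, and a partial transducer run that reads cells of this store in strictly increasing order. For a left move, it also specifies the new anchor $x'$. Its ends are $x,w$, with two exceptions: the left end is $x'$ for a left move, and the right end is Builder's anchor $y$ in state 0 of a split.

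A run in a final state has *target stores*. These consist of the successor position that it serves and the word written for that target, followed by $\dashv$. For a right move there is one target store per possible new anchor. The required bound on the value holds because the run reads a subword.

Define the *internal order* as follows.

- The cells of a store are ordered from left to right.
- Work cells are ordered by proper extension of runs.
- A work cell is below the cells of its source store from the last one read onwards, or below all of them if it has read none.
- A work cell that has written $l$ letters for a target is below the cells numbered $\ge l$ in each corresponding target store of itself or an extension.

This relation is transitive, and both ends increase weakly along it. Put an anchor below a cell if it is $\le$ the left end, and above it if it is $\ge$ the right end. Put one cell *externally* below another if the right end of the first is $\le$ the left end of the second. Together with the order on anchors, these relations form a transitive relation.

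Rules (G0), (G1) and (G3) hold by construction. In (G5), the right end $y$ of the work cell is a witness.

Consider (G2) and (G4) for internally related cells. In (G2), the partner lies in the source store. If it is to be read, the inequality of letters places it strictly after the last cell read. So the extended run is a witness. In (G4), the partner lies in a target store, strictly after the cell holding the letter just written. That cell is a witness.

For externally related cells, separation excludes (G4), since nothing is written for $\mathsf{stop}$. It also excludes (G2), except in state 0 of a split with $q^-=\mathsf{stop}$. There $s=0$, so the run is empty and the transition is the silent one. The run consisting of this transition over the partner's own store is a witness. ∎

## 7 The Lower Bound

Fix a deterministic Turing machine $\mathcal M$, an input $x$, and $k\ge|x|$. We construct an interval program that can simulate $H(k)$ steps of $\mathcal M$.

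### 7.1 Trees and Budgets

Let $\ell=\ell(k)$, and let $\alpha_1>\dots>\alpha_\ell$ be the greedy sequence. Obtain $T_i$ from $\mathrm{code}_k(\alpha_i)$ by adding to each label the parity of its depth, and then adding a new root $\bullet$. Put $T_0=\bullet(*)$, with another new letter $*$. By Lemma 3.3, the sequence $T_0,\dots,T_\ell$ is bad. Parent and child always have different labels.

Let $N_i=\mathrm{tow}(k+c+i)$, where $c$ is a sufficiently large constant depending on $\mathcal M$. The tree $T_i$ will serve as a certificate for the threshold $N_i$.

We write $b:\approx f$ for a *weak assignment*: Spoiler can obtain the stated result but cannot exceed it. Loops of decrements and increments give weak copying, addition, doubling and exponentiation. For a weak logarithm, repeat the following: transfer the counter to an auxiliary one at the rate two for one, at least once; reset it; transfer the auxiliary counter back; increment the result. Iterating these routines $k+c$ times gives $b:\approx N_0$, as well as a test that Spoiler can pass iff a given counter is at least $N_0$.

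A *conservative machine* is a deterministic counter machine whose operations are zero tests and transfers of one unit between counters. We implement a zero test by letting Spoiler choose. The non-zero branch decrements and increments the counter, and the zero branch resets it.

The *total* is the sum of the machine's counters. A machine is started with at most $N_i$ units, all in a counter $b$. Its run is *exact* as long as the total is $N_i$. An exact run is faithful, and a total that has fallen below $N_i$ stays there.

Given $N_i$ units, a conservative machine can determine $i$ by repeated logarithms, parking the units it discards. It can then use these units to simulate a Turing machine, with elementary overhead in space (Minsky, 1967). The tree $T_{i+1}$ is computable in time elementary in $\mathrm{tow}(k+i)$. So for large $c$ we have the following two machines.

- The *walker* computes $T_{i+1}$, or blocks if $i\ge\ell$. It keeps a current node, initially the root. It can report the label of that node, and offer its children one after another for selection.
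- The *simulator* runs $\mathcal M$ on $x$, and blocks if it runs out of units. With $N_\ell$ units it can perform $H(k)$ steps.

### 7.2 The Program

There are two *sides* $\sigma\in\{-,+\}$ and two *levels* $h\in\mathbb Z_2$. The left anchor of a position is its $-$-anchor, and the right anchor is its $+$-anchor. We say that $y'$ lies *beyond $y$ on side* $+$ if $y<y'$, and on side $-$ if $y'<y$.

The anchor colours are $e^\pm$, $\mathsf{hub}$, and $(\sigma,h,a)$ for tree labels $a$. Besides the machine counters, there are a counter $z$ and auxiliary counters. With a second bank of counters, a split can pass weak copies of all values to both halves.

Parameters, including the variable $\tau$ below, are kept in the control state. All procedures except Check are expanded at each call site. Only Grow returns to its caller.

**Algorithm 7.1.**

**Main.** Run Grow$(0,e^-,e^+)$, and then the simulator. If it accepts, go to Audit$(\tau,0)$.

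**Grow$(h,a^-,a^+)$.**

1. Reset the machine counters and set $b:\approx N_0$. Spoiler picks a side $\tau$.
2. Split with colour $\mathsf{hub}$. The half on side $\tau$ of the new anchor runs Seed$(\tau,h)$. The other half continues.
3. Spoiler may return, with the current $\tau$.
4. Otherwise split with colour $\mathsf{hub}$. The half on side $-\tau$ of the new anchor runs Plant$(-\tau,h)$. The other half executes $\mathsf{move}(\tau,a^\tau)$, then $b:\approx2^b$ and $\tau:=-\tau$, and goes to step 3.

In the next two procedures, *mark $a$* is a split with colour $(\tau,h,a)$. The half on side $\tau$ continues with all counters, and the other half enters $\mathsf{stop}$.

**Seed$(\tau,h)$.** Execute $\mathsf{move}(\tau,e^\tau)$, mark $\bullet$, and mark $*$.

**Plant$(\tau,h)$.** Execute $\mathsf{move}(\tau,e^\tau)$ and start the walker. Repeat the following. Builder chooses between going to Audit$(-\tau,h)$ and marking the label of the current node. In the second case, Spoiler then selects a child of that node.

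**Audit$(\sigma,h)$.** Execute $\mathsf{move}(\sigma,(\sigma,h,\bullet))$ and $\mathsf{move}(-\sigma,e^{-\sigma})$. Set $z:\approx$ total, and go to Check$(\sigma,h)$.

**Check$(\sigma,h)$.** Spoiler picks (a) or (b).

- **(a)** Execute $\mathsf{move}(\sigma,(\sigma,h,*))$, test $z\ge N_0$, and execute $\mathsf{lose}$.
- **(b)** Run Grow$(h+1,a^-,a^+)$ with $a^\sigma=(\sigma,h,\bullet)$ and $a^{-\sigma}=e^{-\sigma}$. Continue only if it returns with $\tau=-\sigma$. Then Builder picks (b1) or (b2).
  - **(b1)** Set $b:\approx\lfloor\log_2z\rfloor$ and go to Audit$(-\sigma,h+1)$.
  - **(b2)** Start the walker and repeat the following. If Builder selects a child of the current node, with label $a$, execute $\mathsf{move}(\sigma,(\sigma,h,a))$. If he selects none, go to Audit$(-\sigma,h+1)$. ⋄

The program is computable in time polynomial in $k$. Informally, Spoiler wins Check at a copy of $T_j$ iff $z\ge N_j$. To show this, he grows $T_{j-1}$ on the opposite side. Badness prevents him from using an earlier, cheaper tree. The levels keep the trees grown during a check apart from those that certified the tree being checked.

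### 7.3 Accepting Computations

**Lemma 7.2.** *If $\mathcal M$ accepts $x$ within $H(k)$ steps, the program has no invariant.*

**Proof.** Suppose $\mathcal P$ is an invariant. All anchors considered below lie between the two initial anchors, inclusive, so moves to $e^\pm$ are available. We let Spoiler perform all computations exactly.

A *$(\sigma,h)$-copy* of a tree maps each node with label $a$ to an anchor of colour $(\sigma,h,a)$, with children beyond their parents on side $\sigma$. We prove the following by induction on $j\le\ell$.

> $(\mathrm A_j)$ No position of $\mathcal P$ at the start of Audit$(\sigma,h)$ has total $N_j$ and a $(\sigma,h)$-copy of $T_j$ beyond its $\sigma$-anchor on side $\sigma$.

**Claim.** *Let $i\le\ell$, and assume $(\mathrm A_{i'})$ for all $i'<i$. Suppose Grow$(h,a^-,a^+)$ is entered in $\mathcal P$ with anchors $y^-,y^+$ of colours $a^-,a^+$. Then, for either value of $\tau$, $\mathcal P$ has a position at step 3 with $b=N_i$, with $z$ unchanged, with $(-\tau)$-anchor $y^{-\tau}$, and with a $(\tau,h)$-copy of $T_i$ beyond its $\tau$-anchor on side $\tau$.*

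For $i=0$, the copy is supplied by Seed. For the step from $i$ to $i+1$, both halves of the split in step 4 belong to $\mathcal P$. Throughout Plant$(-\tau,h)$, the total is $N_i$ and the copy of $T_i$ lies beyond the $\tau$-anchor. By $(\mathrm A_i)$, Builder cannot choose the audit, so he marks the current node.

All of Spoiler's selections of a child start from the same resulting position, and all lead to positions in $\mathcal P$. Hence the marks form a copy of the whole of $T_{i+1}$ beyond the new hub. The other half moves back to $y^\tau$ and computes $N_{i+1}$. This proves the claim.

Suppose $(\mathrm A_j)$ fails. Spoiler moves to the root of the copy and enters Check with $z=N_j$. If $j=0$, option (a) reaches $\mathsf{lose}$.

If $j>0$, he takes option (b) and uses the claim with $i=j-1$ and $\tau=-\sigma$. Option (b1) then contradicts $(\mathrm A_{j-1})$. In option (b2) the walker traverses $T_j$, and Spoiler answers each selection by moving along the given copy. So the audit is eventually reached with total $N_{j-1}$, which again contradicts $(\mathrm A_{j-1})$.

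Finally, apply the claim to Main with $i=\ell$. The simulator accepts, contradicting $(\mathrm A_\ell)$. ∎

### 7.4 Non-Accepting Computations

We now define Builder's order. Every anchor has a side. There are three kinds of anchors.

- The *ends* $e^-$ and $e^+$ have sides $-$ and $+$.
- A *mark* $[\sigma,h,i,\nu]$ exists for each side $\sigma$, level $h$, index $i\le\ell$ and node $\nu$ of $T_i$. Its colour is $(\sigma,h,a)$, where $a$ labels $\nu$. It is a *top mark* if $\nu$ is the root.
- A *hub* $\langle\tau,i,\beta\rangle$ exists for each side $\tau$, index $i\in\mathbb N$ and *base* $\beta$. A base is a top mark or the symbol $\mathsf{main}$. The hub has level $h+1$ if $\beta$ has level $h$, and level 0 if $\beta=\mathsf{main}$.

Let $<$ be the least transitive relation with the following properties.

- **(O1)** Each end $e^\sigma$ lies beyond all other anchors on side $\sigma$.
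- **(O2)** Among the marks $[\sigma,h,i,\cdot]$, children lie beyond their parents on side $\sigma$.
- **(O3)** The top mark $[\tau,h,i,\mathrm{root}]$ lies beyond each hub $\langle\tau,i,\beta\rangle$ of level $h$, on side $\tau$.
- **(O4)** A top mark $\beta$ lies, on its own side, beyond all hubs with base $\beta$.
- **(O5)** $\langle-,i,\beta\rangle<\langle+,i',\beta\rangle$ whenever $|i-i'|=1$.

**Lemma 7.3.**

1. *No anchor of side $+$ is below an anchor of side $-$.*
2. *Beyond a mark, on its own side, lie only its descendants and the end.*
3. *Beyond a hub, on its own side, the only top marks are the one given by (O3) and possibly its base.*
4. *Let $y$ be a hub or mark of side $\tau$, level $h$ and index $i$. Every mark of side $-\tau$ and level $h$ beyond $y$ on side $-\tau$ has index $i\pm1$.*

**Proof.** Items 1–3 follow by inspecting (O1)–(O5). For item 4, let $\tau=+$, and consider a sequence of generating steps from the mark in question to $y$. It passes through one hub, or two hubs joined by (O5), and so involves a single base. It cannot both enter and leave the hubs by (O4), since that base has only one side. A single use of (O4) would change the level. Hence (O4) is not used at all, and the side changes through exactly one use of (O5). ∎

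**Lemma 7.4.** *If $\mathcal M$ does not accept $x$, the program has a separated invariant over this order.*

**Proof.** We give a strategy for Builder that maintains the following condition.

> $(*)$ Whenever Check$(\sigma,h)$ is entered, the anchors are $e^{-\sigma}$ and a top mark $\beta=[\sigma,h,j,\mathrm{root}]$, and $z<N_j$.

Under $(*)$, option (a) never reaches $\mathsf{lose}$. By Lemma 7.3(2),(3) no other tree is available, the letter $*$ occurs only in $T_0$, and for $j=0$ the test fails.

*Grow.* Let $\beta$ be the top mark from $(*)$, or $\mathsf{main}$ for the call in Main. Call the two anchors at entry the *homes*. Builder chooses the hubs with base $\beta$ and indices $0,1,2,\dots$ in turn. At step 3, the $\tau$-anchor is then $\langle\tau,i,\beta\rangle$, the other anchor is a home, and $b\le N_i$.

The next hub $\langle-\tau,i+1,\beta\rangle$ lies between these anchors by (O1), (O4) and (O5). The move in step 4 can only return to the home, by Lemma 7.3(3), because the hub's own tree and $\beta$ have different levels. In Seed, Builder uses the marks of $T_0$.

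*Plant.* As long as the walker's run is exact, Builder chooses the mark of index $i+1$ belonging to the current node. This is legal by (O1)–(O3). Once the run is not exact, he chooses the audit. The total is then below $N_i$. By Lemma 7.3(4), Spoiler can reach only a top mark of index $i$ or $i+2$. So $(*)$ is preserved.

*After Grow.* Suppose Grow returns with a hub of index $i$. By Lemma 7.3(3), the subsequent audit can reach only a top mark of index $i$. It therefore suffices to show that the total at this audit is below $N_i$.

In Main, this holds because an exact run of the simulator does not accept.

In Check with $i+1\ge j$, Builder picks (b1). Since $z<N_j\le2^{N_i}$, the total is below $N_i$.

If $i+1<j$, he picks (b2). By badness, $T_{i+1}\not\preceq T_j$. While the run is exact, let $\nu$ be the walker's node, and let $\mu$ be the node of $T_j$ at the $\sigma$-anchor. Builder maintains that $\nu$ and $\mu$ have the same label, but no embedding of the subtree at $\nu$ sends $\nu$ to $\mu$.

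Under this condition, the subtree at some child of $\nu$ does not embed strictly below $\mu$. Builder selects that child. Its label differs from that of $\mu$, so by Lemma 7.3(2) Spoiler can only move to a proper descendant of $\mu$. The condition is restored. Hence the audit is reached only after the run has ceased to be exact.

Thus the reachable positions form an invariant.

*Separation.* Call a position *central* if its $\sigma$-anchor has side $\sigma$ for both $\sigma$. By Lemma 7.3(1), central positions are never in series.

Apart from $\mathsf{stop}$, non-central positions occur only in the half of a split that runs Seed$(\tau,h)$ or Plant$(\tau,h)$, up to the first move of an audit. Consider a state of this phase, together with the states other than $\mathsf{stop}$ that are joined to it as source or target of an instruction. In all reachable positions with these states, the $\tau$-anchor is $e^\tau$ or a mark of side $\tau$ and level $h+1$. The other anchor is never of this kind.

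By Lemma 7.3(2), only anchors of this kind lie beyond such an anchor on side $\tau$. Hence no two of these positions are in series. ∎

### 7.5 Consequences

**Theorem 7.5.** *For all $2\le m<n$, satisfiability in $\mathsf K_{n,m}$ is $\mathbf F_{\varphi_\omega(0)}$-complete, with or without TBoxes.*

**Proof.** Membership is Theorem 4.5. For hardness, let $\mathcal M$ decide a language in time $H(p(|x|))$, and put $k=|x|+p(|x|)$. Apply Lemmas 6.2 and 5.2 to Algorithm 7.1, and internalize the TBox. This takes time polynomial in $k$.

If $\mathcal M$ accepts $x$, then by Lemma 7.2 the resulting concept has no weakly pretransitive model. Otherwise, by Lemma 7.4, it has a pretransitive model. The class is closed under complement. ∎

The reduction separates weakly pretransitive from pretransitive satisfiability, so it covers a whole interval of logics.

**Corollary 7.6.** *For $m\ge2$, every normal modal logic between $\mathsf K\oplus(\Diamond^{m+1}p\to\bigvee_{i\le m}\Diamond^ip)$ and $\mathsf K_{m+1,m}$ is $\mathbf F_{\varphi_\omega(0)}$-hard.*

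The finite model property of $\mathsf K_{n,m}$ is a $\Pi^0_2$ sentence: every formula has a derivation or a finite pretransitive countermodel. We use the following classical fact (Wainer, 1972; Buchholz & Wainer, 1987). Every provably total function of PA is eventually dominated by a Hardy function $h_\alpha$ with $\alpha<\varepsilon_0$. Here $h_0(x)=x$, $h_{\alpha+1}(x)=h_\alpha(x+1)$ and $h_\lambda(x)=h_{\lambda[x]}(x)$, with the standard fundamental sequences.

**Corollary 7.7.** *For $2\le m<n$, no decision procedure for $\mathsf K_{n,m}$ is provably total in PA. The finite model property of $\mathsf K_{n,m}$ is true but not provable in PA.*

**Proof.** Evaluating $h_\alpha(k)$ produces a descending sequence of at least $h_\alpha(k)-k$ ordinals. Since $|\lambda[x]|\le(x+1)|\lambda|$, the $i$-th of them has norm at most $|\alpha|(k+i+1)^i$. For large $k$ this is at most $\mathrm{tow}(k+i)$ for all $i$. Hence $h_\alpha(k)\le k+\ell(k)\le H(k)$, and $H$ eventually dominates every provably total function of PA.

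By diagonalization, some language $L$ is decidable in time $H(|x|+O(1))$, but by no machine whose running time is eventually bounded by $H(|x|)$. A provably total decision procedure for $\mathsf K_{n,m}$, composed with the reduction of Theorem 7.5, would decide $L$ with a provably total running time. This is impossible.

The finite model property holds by Theorem 4.5. If PA proved it, the parallel search for a derivation and a finite countermodel would be a provably total decision procedure. ∎

## 8 Summary

**Complexity.** We have determined the complexity of all pretransitive logics $\mathsf K_{n,m}$ with $2\le m<n$. Both bounds are governed by the length of controlled bad sequences of trees. Such sequences arise in the blocking labels of Algorithm 4.2, and Algorithm 7.1 forces a model to contain them.

**Finite models.** A bound on the size of countermodels gives a decision procedure. By Corollary 7.7, no such bound is provably total in PA. In particular, no filtration argument with a primitive recursive size bound can establish the finite model property, even for $\mathsf K\oplus(\Box\Box p\to\Box\Box\Box p)$.

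**Open questions.** For the least $m$-transitive logics we have proved only the lower bound. Our reduction also uses an unbounded number of concept names, and we leave open the complexity when that number is fixed.
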